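\documentclass[reqno,12pt,a4paper,oneside]{amsart}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[defi]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=\textup{(\arabic*)},leftmargin=1.1cm}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\udim}{udim}
\DeclareMathOperator{\coh}{coh}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
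\newcommand{\cV}{\mathcal V}
\newcommand{\fU}{\mathfrak U}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\sS}{\mathsf S}
\newcommand{\sV}{\mathsf V}
\newcommand{\eps}{\varepsilon}

\title[Simple Noetherian rings of finite global dimension]{A simple Noetherian ring of finite global dimension need not be Morita equivalent to a domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every simple Dedekind prime ring is Morita equivalent to a domain.
By work of Faith, Michler, and Stafford, so is every simple Noetherian ring that has global dimension at most two, or finite global dimension and Krull dimension one.
We show that finite global dimension alone does not suffice, which settles a problem from the 1970s.
Over every finite field we construct a simple left and right Noetherian algebra of global dimension three that is not Morita equivalent to a domain.
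\end{abstract}

\maketitle

\section{Introduction}

In this paper rings are unital, and a Noetherian ring is one that is both left and right Noetherian.
If $R$ is a simple Noetherian ring of finite global dimension, then a uniform right ideal has a finite projective resolution.
Hence the uniform dimension induces an epimorphism $\udim\colon K_0(R)\to\mathbb Z$, and $K_0(R)\cong G(R)\times\mathbb Z$, where $G(R)$ is the kernel.
Two questions arise: which groups $G(R)$ occur, and which classes in $K_0(R)$ contain projective modules?

In global dimension one, where $R$ is a simple Dedekind prime ring and $G(R)$ is its class group, both questions have been answered.
Smertnig \cite{Sme17}, extending the commutative theorem of Claborn \cite{Cla66}, showed that all abelian groups occur.
It is classical that every class of positive rank contains a projective module (see \cite[Chapter 5]{MR01}).
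In higher dimension, Stafford's analogues of the theorems of Serre and Bass control projective modules whose rank is large compared with the Krull dimension (see \cite{Sta77} and the survey \cite{Bel25}).
The basic problem in small rank is whether there is any projective module of rank one.
By a theorem of Hart and Robson \cite{HR70}, a simple Noetherian ring has a uniform projective right ideal precisely when it is Morita equivalent to a domain.
So the problem asks for a Noetherian version of the Wedderburn--Artin theorem.

This circle of questions goes back to Faith, who asked in \cite{Fai64} whether a simple Noetherian ring with zero divisors must contain a nontrivial idempotent.
Zalesski\u{\i} and Neroslavski\u{\i} \cite{ZN77} found a counterexample, and Stafford \cite{Sta78} used it to obtain a simple Noetherian ring that is not Morita equivalent to a domain.
These examples have infinite global dimension.
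In the other direction, Faith and Michler proved that a simple Noetherian ring of global dimension at most two is Morita equivalent to a domain (see \cite[Chapter 2]{CF75}).
Stafford \cite{Sta79} proved the same for simple Noetherian rings of finite global dimension and Krull dimension one.
To our knowledge, the general case of finite global dimension has been open since then.
We answer it in the negative, in the first dimensions not covered by these two theorems.

\begin{thm}\label{t-main}
Let $k$ be a finite field and $n\ge 2$.
There exists a countable simple Noetherian ring $R$ with center $k$ and uniform dimension $n$ such that
\begin{enumerate}
\item $R$ has global dimension $3$, and left and right Krull dimension at most $2$;
\item no finitely generated projective right $R$-module is uniform.
\end{enumerate}
In particular, $R$ is not Morita equivalent to a domain.
If $n=2$, then $R$ has zero divisors but no idempotents other than $0$ and $1$.
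\end{thm}

Since $\udim$ is surjective, the group $K_0(R)$ cannot supply the obstruction.
Instead we attach an obstruction to each object of rank one separately.
The difficulty is to do so while keeping the ring Noetherian.
We work with abelian categories, and the ring appears only at the end.
There are four steps.

\begin{enumerate}
\item Start with the coherent sheaves on an elliptic curve over $k$, and a stable bundle $P$ of rank $n$.
We equip this category with a \emph{marking}, which is an exact functor together with three subfunctors.
A marking divides the torsion-free objects into regular and singular ones, and it singles out the \emph{admissible} exact sequences.
Because the class number of the curve is finite, we can make $P$ regular and all line bundles singular.
\item Given an admissible sequence, enlarge the category so that the sequence splits.
This is a categorical form of adjoining an indeterminate.
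It creates new objects of rank one, but they satisfy the same finiteness property as the line bundles in (1).
\item Extend the marking to the larger category, and make the new objects of rank one singular.
\item Iterate until all admissible sequences split, and put $R=\End(P)$.
The $R$-modules are then governed by the marking: third syzygies are projective, while projective modules are regular and therefore do not have rank one.
\end{enumerate}

Steps (2) and (3) are summarized in Theorem~\ref{t-step}.
Section~\ref{s-background} collects the categorical tools, and Section~\ref{s-construction} contains the construction.

\begin{remark}
Several ideas are adapted from earlier work.
Bergman \cite{Ber74} adjoins universal maps between projective modules.
The division into positive, negative, and torsion objects, and localization at torsion objects, come from the work of Cohn \cite[Chapter 5]{Coh06} and Schofield \cite{Sch85} on hereditary rings.
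The category $\cT$ below is a category of semistable objects in the sense of King \cite{Kin94}.
The function $\delta$ plays the role of the predimension in Hrushovski's constructions \cite{Hru93}.
None of the results of these papers are needed in the proof.
\end{remark}

\section{Background: Exact functors and tilting}\label{s-background}

We fix a finite field $k$.
All categories and functors are $k$-linear.
A category is \emph{countable} if it has countably many isomorphism classes and countable sets of morphisms.
An abelian category is \emph{Noetherian} if all of its objects are.
The dual of a $k$-vector space $V$ is $V^*$.

\subsection{Exact functors}
Unless we say otherwise, a \emph{functor on} an abelian category $\cH$ is a contravariant functor $F$ from $\cH$ to $k$-vector spaces of arbitrary dimension.
For $f\colon Z\to Z'$ and $e\in F(Z')$ we write $ef$ for $F(f)(e)\in F(Z)$.
We call $F$ \emph{flasque} if it takes monomorphisms to surjections.
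If $E$ is exact and $Z\to Z'$ is an epimorphism, we regard $E(Z')$ as a subspace of $E(Z)$.

\begin{prop}[{\cite[Chapitre II]{Gab62}}]\label{p-gabriel}
The left exact functors on an essentially small abelian category form a Grothendieck category in which kernels are computed objectwise.
Its injective objects are exact functors.
\end{prop}

Thus there is a faithful exact functor, namely an injective cogenerator.
Moreover, if $F_0\subset F$ are left exact functors, then $F_0$ is the kernel of a morphism from $F$ to an exact functor.
The same statements hold for covariant functors.

Let $\cV$ be the Serre quotient of the category of $k$-vector spaces by the finite-dimensional ones.
A complex of vector spaces is exact in $\cV$ if and only if its cohomology spaces are finite-dimensional.

\subsection{Curve categories}
Let $\cH$ be an abelian category with a function $\rk$ from its objects to the nonnegative integers that is additive on short exact sequences.
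An object is \emph{torsion} if it has rank $0$.
It is a \emph{lattice} if it has no nonzero torsion subobject.
We will use the following observation twice.
\begin{equation}\label{e-noeth}
\parbox{0.85\textwidth}{If torsion objects have finite length and every object has a largest torsion subobject, then $\cH$ is Noetherian.}
\end{equation}
Indeed, in an ascending chain $Z_1\subset Z_2\subset\cdots\subset Z$ the rank is constant from some $Z_j$ on, and the rest of the chain corresponds to a chain in the torsion subobject of $Z/Z_j$.

\begin{defi}
We call $(\cH,\rk)$ a \emph{curve category} if $\cH$ is countable and Noetherian, and the following hold.
\begin{enumerate}[label=(C\arabic*)]
\item Every torsion object has only finitely many subobjects.
\item The Serre quotient of $\cH$ by the torsion objects is equivalent to the category of finite-dimensional vector spaces over a division $k$-algebra $Q$, and $\rk Z$ is the dimension of the image $Z_Q$ of $Z$.
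\item Every object is a quotient of a lattice.
\end{enumerate}
\end{defi}

The coherent sheaves on a connected smooth projective curve over $k$ form a curve category, whose lattices are the vector bundles.

A functor on a curve category is \emph{almost exact} if it takes every short exact sequence \emph{of lattices} to a short exact sequence in $\cV$.

\begin{lemma}\label{l-tilde}
Let $E$ be an exact functor on a curve category $\cH$, and let $F\subset E$ be a flasque and almost exact subfunctor.
Then $E$, viewed as a functor to $\cV$, has an exact subfunctor $\widetilde F$ that agrees with $F$ on lattices.
\end{lemma}

\begin{proof}
Given $Z$, choose an exact sequence $0\to Z_1\to Z_0\to Z\to 0$ with $Z_0$ a lattice.
Put $\widetilde F(Z)=E(Z)\cap F(Z_0)$, so that
\begin{equation}\label{e-tilde}
0\to\widetilde F(Z)\to F(Z_0)\to F(Z_1)\to 0
\end{equation}
is exact.
If $Z_0'\to Z_0$ is an epimorphism of lattices, then $E(Z_0)\cap F(Z_0')=F(Z_0)$ in $\cV$.
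By taking fiber products, we see that any two choices of $Z_0$ are dominated by a third, and that every morphism lifts to suitable choices.
Hence $\widetilde F$ is a well-defined subfunctor with values in $\cV$.
Every short exact sequence in $\cH$ is a quotient of a split exact sequence of lattices, and the kernel is an exact sequence of lattices.
Exactness of $\widetilde F$ now follows from \eqref{e-tilde} and the nine lemma.
\end{proof}

\subsection{Tilts and Serre quotients}
A \emph{torsion pair} in an abelian category $\cK$ is a pair $(\cN,\cP)$ of strictly full subcategories such that $\Hom(\cN,\cP)=0$ and every object has a subobject in $\cN$ with quotient in $\cP$.

\begin{prop}[{\cite[Chapter I, \S2]{HRS96}}]\label{p-hrs}
Let $(\cN,\cP)$ be a torsion pair in $\cK$. Then
\[
\cK^\sharp=\{\,U\in D^b(\cK)\mid H^0U\in\cP,\ H^1U\in\cN,\ H^jU=0\text{ for }j\ne0,1\,\}
\]
is the heart of a t-structure.
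In particular, $\cK^\sharp$ is abelian, its short exact sequences are the distinguished triangles with all three terms in $\cK^\sharp$, and $\Ext^1_{\cK^\sharp}(U,U')=\Hom(U,U'[1])$.
\end{prop}

Every $U\in\cK^\sharp$ lies in an exact sequence $0\to H^0U\to U\to(H^1U)[-1]\to0$.
The long exact cohomology sequence shows that $\cP$ is closed under quotients in $\cK^\sharp$.
A sequence with all three terms in $\cP$ is short exact in $\cK$ if and only if it is short exact in $\cK^\sharp$.

Let $\cS$ be a Serre subcategory of a Noetherian abelian category, and call an object \emph{reduced} if it has no nonzero subobject in $\cS$.
In the Serre quotient every object is isomorphic to a reduced one, so we take the reduced objects as the objects of the quotient.
Its morphisms $U\to U'$ are then given by $\varinjlim\Hom(U_1,U')$, where $U_1$ runs through the subobjects of $U$ with $U/U_1\in\cS$.
Every subobject in the quotient is the image of a subobject in the original category.
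See \cite[Chapitre III]{Gab62}.

\section{Construction and main results}\label{s-construction}

\subsection{Markings}

\begin{defi}
A \emph{marking} of a curve category $\cH$ consists of an exact functor $E$ and flasque, almost exact subfunctors $A$, $B$, $C$ with $C\subset A\cap B$, such that
\[
\Sigma(Z)=\bigl(A(Z)\cap B(Z)\bigr)/C(Z)
\]
is finite-dimensional for every lattice $Z$.
The marking is \emph{faithful} if $E$ is faithful.
A lattice $Z$ is \emph{regular} if $\Sigma(Z)=0$, and \emph{singular} otherwise.
\end{defi}

Direct sums and direct summands of regular lattices are regular.
The direct sum of two markings is a marking.
On lattices, the sequence
\begin{equation}\label{e-mv}
0\to C\to A\oplus B\to A+B\to0
\end{equation}
is exact in $\cV$.
Hence the flasque functor $A+B$ is almost exact as well.
We put
\[
\Phi=\{A,B,C,A+B\}\qquad\text{and}\qquad\Psi=\{0,A,B,A+B\}.
\]
For an exact sequence of lattices $\eps\colon 0\to W\to Y\to X\to0$ and $F\in\Phi$, the \emph{defect}
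\[
\partial_F(\eps)=\bigl(E(X)\cap F(Y)\bigr)/F(X)
\]
is finite-dimensional.
It vanishes if and only if $0\to F(X)\to F(Y)\to F(W)\to0$ is exact.
We call $\eps$ \emph{admissible} if $\partial_F(\eps)=0$ for all $F\in\Phi$.
Split sequences are admissible.

\begin{lemma}\label{l-adm}
Let $\eps$ be as above, and suppose that $\partial_F(\eps)=0$ for $F=A$, $B$, $A+B$.
\begin{enumerate}
\item The map $(A\cap B)(Y)\to(A\cap B)(W)$ is surjective.
In particular, if $Y$ is regular, then so is $W$.
\item If $X$ is regular, then $\eps$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Lift $w\in(A\cap B)(W)$ to $a\in A(Y)$ and to $b\in B(Y)$.
Then $a-b\in E(X)\cap(A+B)(Y)$, so $a-b=a_0-b_0$ with $a_0\in A(X)$ and $b_0\in B(X)$.
The element $a-a_0=b-b_0$ lifts $w$.

(2) We have $E(X)\cap C(Y)\subset A(X)\cap B(X)=C(X)$.
\end{proof}

The next lemma produces all of our singular lattices.

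\begin{lemma}\label{l-create}
Let $\fU^-$ and $\fU^+$ be sets of lattices in a curve category such that
\begin{equation}\label{e-theta}
\Theta(Z)=\bigoplus_{U\in\fU^-}\Hom(Z,U)\ \oplus\bigoplus_{U\in\fU^+}\Hom(U,Z)^*
\end{equation}
is finite-dimensional for every lattice $Z$.
Then there is a faithful marking with $\Sigma\cong\Theta$, for which every short exact sequence of regular lattices is admissible.
\end{lemma}

\begin{proof}
Let $U\in\fU^-$.
The exact functor $V_U\colon Z\mapsto\Hom_Q(Z_Q,U_Q)$ contains $\Hom(-,U)$, because $U$ is a lattice.
By Proposition~\ref{p-gabriel}, there are an exact functor $I_U$ and a morphism $\varphi\colon V_U\to I_U$ with kernel $\Hom(-,U)$.
In $E_U=V_U\oplus I_U$, let $A_U=V_U\oplus0$, let $B_U$ be the graph of $\varphi$, and let $C_U=0$.
Then $A_U\cap B_U\cong\Hom(-,U)$.

Let $U\in\fU^+$.
Embed $\Hom(U,-)$ in a covariant exact functor $I_U$.
Put $E_U=A_U=B_U=I_U^*$ and $C_U=(I_U/\Hom(U,-))^*$.
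The quotient of a left exact covariant functor by a left exact subfunctor preserves monomorphisms, so $C_U$ is flasque.
Here $(A_U\cap B_U)/C_U\cong\Hom(U,-)^*$.

Take the direct sum of all these data and of a faithful exact functor with three zero subfunctors.
Then $\Sigma\cong\Theta$, and $A$ and $B$ are exact.
Moreover, $C$ is contained in the exact functor $\bigoplus_{U\in\fU^+}E_U$, and the quotient is a summand of $\Theta$.
Thus $C$ is almost exact, and it is exact on short exact sequences of regular lattices.
On regular lattices $A+B=(A\oplus B)/C$, so such sequences are admissible.
\end{proof}

\begin{prop}\label{p-start}
Let $\Gamma$ be an elliptic curve over $k$, and let $n\ge2$.
Then $\coh\Gamma$ has a faithful marking for which all line bundles are singular and some vector bundle $P$ of rank $n$ is regular.
\end{prop}

\begin{proof}
We recall Atiyah's construction of stable bundles of degree $1$.
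Let $P_1$ be a line bundle of degree $1$.
If $P_m$ has rank $m$ and degree $1$, then $\Ext^1(P_m,\cO)\neq0$ by the Riemann--Roch theorem.
Choose a nonsplit extension $0\to\cO\to P_{m+1}\to P_m\to0$.

We claim that $P_m$ has no proper subsheaf of positive degree.
This is clear for $m=1$.
If $Z\subset P_{m+1}$ has positive degree, then so has its image in $P_m$, and by induction this image is $P_m$.
Hence $Z\cap\cO$ has degree $0$, so it is $0$ or $\cO$.
It is not $0$, because the extension does not split.
Thus $Z=P_{m+1}$.

Let $P=P_n$.
Let $\fU^-$ and $\fU^+$ be sets of representatives for the line bundles of degree $\le0$ and of degree $>0$, respectively.
The kernel of a nonzero map from $P$ to a member of $\fU^-$, or the image of a nonzero map from a member of $\fU^+$ to $P$, would contradict the claim.
Hence $\Theta(P)=0$.

Let $Z$ be any vector bundle.
The degrees of the line bundles $U$ with $\Hom(Z,U)\ne0$ are bounded below, and the degrees of those with $\Hom(U,Z)\ne0$ are bounded above.
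Since $\operatorname{Pic}^0(\Gamma)$ is finite, $\Theta(Z)$ is finite-dimensional.
Clearly $\Theta(U)\ne0$ for every line bundle $U$, so Lemma~\ref{l-create} gives the marking.
\end{proof}

\subsection{Splitting an exact sequence}\label{ss-split}
In this subsection and the next, we fix a curve category $\cH$ and an exact sequence of nonzero lattices
\[
\eps\colon\quad0\to W\to Y\xrightarrow{\ \pi\ }X\to0 .
\]
Let $\cK$ be the category of triples $M=(\Delta,Z,\mu)$, where $\Delta$ is a finite-dimensional $k$-vector space, $Z\in\cH$, and $\mu\colon\Delta\to\Hom(Y,Z)$ is linear.
Morphisms are compatible pairs of maps.
We usually omit $\mu$.
The category $\cK$ is abelian, with kernels and cokernels formed componentwise, and it is countable and Noetherian.
We identify $Z\in\cH$ with $(0,Z)$, and we define an additive function by
\[
\delta(\Delta,Z)=\rk Z-\rk X\cdot\dim\Delta .
\]

Write $\Delta Y\subset Z$ for the image of $\Delta\otimes Y\to Z$, and call $(\Delta,Z)$ \emph{tight} if $Z/\Delta Y$ is torsion.
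Since $k$ is finite, $\Delta$ has only finitely many subspaces.
Together with (C1), this gives:
\begin{equation}\label{e-tight}
\text{Every object of $\cK$ has only finitely many tight subobjects.}
\end{equation}

Let $\Lambda=(k,Y)$ and $\Omega=(k,X)$, with $\mu(1)=\mathrm{id}_Y$ and $\mu(1)=\pi$, respectively.
Their proper subobjects are the sublattices of $Y$ and of $X$.
We have $\delta(\Lambda)>0$ and $\delta(\Omega)=0$, and there is an exact sequence
\begin{equation}\label{e-omega}
0\to W\to\Lambda\to\Omega\to0 .
\end{equation}

Let $\cP$ consist of the objects all of whose subobjects have $\delta\ge0$.
Let $\cN$ consist of the objects all of whose nonzero quotients have $\delta<0$.
Put $\cT=\{\,M\in\cP\mid\delta(M)=0\,\}$.
The class $\cP$ is closed under subobjects and extensions, and it contains $\cH$, $\Lambda$, and $\Omega$.

\begin{lemma}\label{l-pair}
\begin{enumerate}
\item $(\cN,\cP)$ is a torsion pair. If $(\Delta,Z)\in\cN$, then $Z=\Delta Y$.
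\item The kernel and the image of a morphism from an object of $\cT$ to an object of $\cP$ lie in $\cT$, and its cokernel lies in $\cP$.
In particular, $\cT$ is an abelian subcategory of $\cK$.
Each object of $\cT$ has finitely many subobjects in $\cT$.
\item If $S=(\Delta,Z)$ is a simple object of $\cT$ with $\Delta\ne0$, then $Z=\Delta Y$ and $Z$ is a lattice.
\item Every $M\in\cP$ has a subobject $Z'\in\cH$ with $M/Z'\in\cT$.
\end{enumerate}
\end{lemma}

We call the objects in (3) the \emph{new simple objects}.
One of them is $\Omega$, and $\End(\Omega)=k$.
The remaining simple objects of $\cT$ are the simple torsion objects of $\cH$.

\begin{proof}
(1) Clearly $\Hom(\cN,\cP)=0$.
Given $M$, consider the finitely many subobjects of the form $(\Delta',\Delta'Y)$.
Among those for which $\delta$ is least, let $N$ be a minimal one.
Since $\delta(\Delta',Z')\ge\delta(\Delta',\Delta'Y)$, the subobject $N$ minimizes $\delta$ among all subobjects of $M$, and $\delta$ is strictly larger on the proper subobjects of $N$.
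Hence $N\in\cN$ and $M/N\in\cP$.
For the second claim, note that $Z/\Delta Y$ is a quotient of $(\Delta,Z)$ with $\delta\ge0$.

(2) The image has $\delta\le0$ as a quotient of an object of $\cT$, and $\delta\ge0$ as a subobject of an object of $\cP$.
The first two claims follow by additivity.
Objects of $\cT$ are tight, so the last claim follows from \eqref{e-tight}.

(3) Both $(\Delta,\Delta Y)$ and the torsion subobject of $Z$ are subobjects of $S$ that lie in $\cT$.

(4) Choose a subobject $Z'\in\cH$ that is maximal with $M/Z'\in\cP$, and write $M/Z'=(\Delta,Z)$.
Suppose that $\delta(\Delta,Z)>0$.
By (2), $(\Delta,Z)$ has a largest subobject $(\Delta_0,Z_0)$ in $\cT$, and $\rk Z-\rk Z_0\ge\delta(\Delta,Z)>0$.
By (C2), there is a subobject $Z_1\subset Z$ of rank $1$ that is not contained in $Z_0$.
A subobject of $(\Delta,Z)$ containing $Z_1$ does not lie in $\cT$, so it has $\delta\ge1$.
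Hence $(\Delta,Z)/Z_1\in\cP$, contrary to the maximality of $Z'$.
\end{proof}

Let $\cK^\sharp$ be the tilt from Proposition~\ref{p-hrs}.
The function $\rk U=\delta(H^0U)-\delta(H^1U)$ is additive and nonnegative on $\cK^\sharp$, and its torsion objects are the objects of $\cT$.
A morphism from $T\in\cT$ to $U$ factors through $H^0U$.
By Lemma~\ref{l-pair}(2), the largest subobject of $H^0U$ in $\cT$ is therefore the largest torsion subobject of $U$.
Thus $\cK^\sharp$ is Noetherian by \eqref{e-noeth}, and $U$ is a lattice if and only if every nonzero subobject of $H^0U$ in $\cK$ has $\delta>0$.

Let $\cS\subset\cT$ consist of the objects all of whose composition factors are isomorphic to $\Omega$.
Put
\[
\cH'=\cK^\sharp/\cS,
\]
and let $i\colon\cH\to\cH'$ be the natural functor.
The lattices of $\cH'$ are those of $\cK^\sharp$.
By \eqref{e-omega}, the map $iW\to\Lambda$ is an isomorphism in $\cH'$.
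Hence the inclusion $Y\subset\Lambda$ defines a retraction
\[
r\colon iY\to\Lambda\cong iW,
\]
and $i\eps$ splits.

\begin{prop}\label{p-curve}
Every object of $\cK^\sharp$ embeds in an object of $\cP$.
The category $\cH'$ is a curve category.
The functor $i$ is exact, and it preserves ranks, lattices, and simple torsion objects.
\end{prop}

\begin{proof}
By (C3), every $(\Delta,Z)\in\cK$ is a quotient of $(\Delta\otimes\Lambda)\oplus Z_0$ for some lattice $Z_0\in\cH$.
This object lies in $\cP$ and is a lattice in $\cK^\sharp$.
Represent $U\in\cK^\sharp$ by a complex $M^0\to M^1$.
After pulling back along an epimorphism onto $M^1$, we may assume that $M^1\in\cP$.
Then $M^0$ is an extension of a subobject of $M^1$ by $H^0U$, so $M^0\in\cP$.
Hence $0\to U\to M^0\to M^1\to0$ is exact in $\cK^\sharp$.
This proves the first claim.
Moreover, $M^0$ is a quotient of a lattice in $\cK^\sharp$, and hence so is its subobject $U$.
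This gives (C3).

The category $\cH'$ is countable and Noetherian, and (C1) follows from Lemma~\ref{l-pair}(2).
The claims about $i$ are immediate from the description of the torsion subobjects.
The functor $\cH\to\cK^\sharp/\cT$ factors through the category of $Q$-vector spaces.
Thus every object in its image is a direct sum of copies of one object of rank $1$, which is simple.
By the first claim and Lemma~\ref{l-pair}(4), every object of $\cK^\sharp/\cT$ embeds in such a direct sum.
So this category is semisimple with one simple object, and (C2) holds.
\end{proof}

The next result is the finiteness property on which the construction rests.

\begin{prop}\label{p-rankone}
There are sets $\fU^-$ and $\fU^+$ of lattices in $\cH'$ with the following properties.
\begin{enumerate}
\item Every lattice of rank $1$ in $\cH'$ is isomorphic to a member of $\fU^-\cup\fU^+$, or to $iZ$ for a lattice $Z\in\cH$.
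\item The space $\Theta(U)$ defined by \eqref{e-theta} is finite-dimensional for every lattice $U\in\cH'$, and $\Theta(iZ)=0$ for every lattice $Z\in\cH$.
\end{enumerate}
\end{prop}

\begin{proof}
A lattice of rank $1$ is of one of two kinds.
Either it is an object $M\in\cP$ with $\delta(M)=1$ all of whose nonzero subobjects have $\delta\ge1$, and then all proper quotients of $M$ have $\delta\le0$.
Or it is $N[-1]$ with $N\in\cN$ and $\delta(N)=-1$, and then all proper subobjects of $N$ have $\delta\ge0$.
Let $\fU^+$ consist of the $M\notin\cH$ with $\Hom_\cK(M,\Omega)=0$, and let $\fU^-$ consist of the $N[-1]$ with $\Hom_\cK(\Omega,N)=0$.
In both cases we take one object from each isomorphism class in $\cK$.

(1) Suppose that there is a nonzero map $M\to\Omega$.
If it is injective, then $M$ is a proper subobject of $\Omega$, so $M\in\cH$.
Otherwise its image has $\delta\le0$ and hence is all of $\Omega$.
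The kernel is then a lattice of the first kind, isomorphic to $M$ in $\cH'$, with smaller $\dim\Delta$.

Suppose that there is a nonzero map $\Omega\to N$.
If it is injective, then $(N/\Omega)[-1]$ is a lattice of the second kind, isomorphic to $N[-1]$ in $\cH'$, with smaller $\dim\Delta$.
Otherwise its kernel is a nonzero lattice $Z\in\cH$, so its image has $\delta<0$ and hence is all of $N$.
Then $0\to N[-1]\to Z\to\Omega\to0$ is exact in $\cK^\sharp$, and $N[-1]\cong iZ$ in $\cH'$.
In both cases (1) follows by induction on $\dim\Delta$.

(2) Let $U$ be a lattice and $M=(\Delta,Z)\in\fU^+$.
Since $M$ has no nonzero quotient in $\cS$,
\[
\Hom_{\cH'}(M,U)=\Hom_{\cK^\sharp}(M,U)=\Hom_\cK(M,H^0U).
\]
A nonzero map $M\to H^0U$ is injective, since otherwise its image would be a nonzero subobject of $H^0U$ with $\delta\le0$.
As $\Delta\neq0$, there is no such map if $U$ comes from $\cH$.
The proper quotient $Z/\Delta Y$ of $M$ has $\delta\le0$, so $M$ is tight.
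By \eqref{e-tight}, only finitely many subobjects of $H^0U$ occur as images of members of $\fU^+$.
Since $M$ is tight and $Z$ is a lattice, an endomorphism of $M$ is determined by its action on $\Delta$.
So $\End_\cK(M)$ is finite, and there are only finitely many nonzero maps from members of $\fU^+$ to $U$.

Now let $N[-1]\in\fU^-$.
We have $\Hom(\Omega,N[-1])=0$ and $\Ext^1_{\cK^\sharp}(\Omega,N[-1])=\Hom_\cK(\Omega,N)=0$.
Hence, with $N'=H^1U$,
\[
\Hom_{\cH'}(U,N[-1])=\Hom_{\cK^\sharp}(U,N[-1])=\Hom_\cK(N',N).
\]
This vanishes if $U$ comes from $\cH$.
A nonzero map $N'\to N$ has an image with $\delta<0$, so it is surjective.
Its kernel $(\Delta_1,Z_1)$ therefore has $\delta(\Delta_1,Z_1)=\delta(N')+1$.
On the other hand, $(\Delta_1,\Delta_1Y)$ is a proper subobject of $N'\in\cN$, so $\delta(\Delta_1,\Delta_1Y)\ge\delta(N')+1$.
Thus the kernel is tight, and there are finitely many possible kernels by \eqref{e-tight}.
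Moreover, $\End_\cK(N)$ is finite by Lemma~\ref{l-pair}(1).
So there are only finitely many nonzero maps from $U$ to members of $\fU^-$.
\end{proof}

\subsection{Extending a marking}
A \emph{system} is a pair $\sF=(F,D)$ consisting of a functor $F$ on $\cH$ and a $k$-vector space $D$, together with a linear map $\nu\colon D\to F(Y)$.
Subsystems and quotients are formed componentwise.
For $M=(\Delta,Z,\mu)\in\cK$, let $c(M,\sF)$ be the complex
\[
\Hom(\Delta,D)\oplus F(Z)\to\Hom(\Delta,F(Y)),\qquad(g,e)\mapsto\bigl(d\mapsto\nu(g(d))-e\mu(d)\bigr),
\]
placed in degrees $0$ and $1$.
Denote its cohomology by $h^0(M,\sF)$ and $h^1(M,\sF)$.
This complex is exact in $\sF$ and commutes with directed unions of systems.
It is contravariant in $M$, and it is exact in $M$ if $F$ is exact.

A new simple object $S=(\Delta,Z,\mu)$ defines a system $\sS=(V_S,\Delta)$, where $V_S$ is the exact functor $Z'\mapsto\Hom_Q(Z'_Q,Z_Q)$ and $\nu=\mu$.
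Because $Z$ is a lattice,
\[
h^0(M,\sS)=\Hom_\cK(M,S)\qquad\text{whenever }M=(\Delta',\Delta'Y).
\]
Indeed, a map $\Delta'\otimes Y\to Z$ factors through $\Delta'Y$ as soon as it does so over $Q$.
Call a system \emph{cellular} if it is the union of a continuous well-ordered chain of subsystems that starts at $0$ and has factors of the form $\sS$.
Since $\Hom(\cN,\cT)=0$, Lemma~\ref{l-pair}(1) gives
\begin{equation}\label{e-cell}
h^0(N,\sV)=0\qquad\text{for $N\in\cN$ and $\sV$ cellular.}
\end{equation}

\begin{lemma}\label{l-hull}
Let $\sF=(F,D)$ be a system with $F$ flasque.
Then $\sF$ is a subsystem of a system $\sF^+=(F\oplus V,D\oplus D')$, with $V$ exact, such that
\begin{enumerate}
\item the quotient $(V,D')$ is cellular;
\item $h^0(\Omega,\sF^+)=h^0(\Omega,\sF)$;
\item $h^1(M,\sF^+)=0$ for all $M\in\cP$;
\item $h^0(M,\sF^+)\to h^0(M_1,\sF^+)$ is surjective if $M_1\subset M$ and $M/M_1\in\cP$.
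\end{enumerate}
\end{lemma}

We call such a system a \emph{hull} of $\sF$.

\begin{proof}
Let $S=(\Delta,Z,\mu)$ be a new simple object, and let $\eta\colon\Delta\to F(Y)$ represent a nonzero class in $h^1(S,\sF)$.
Form $\sF_\eta=(F\oplus V_S,D\oplus\Delta)$, with $\nu(d)=(\eta(d),\mu(d))$ for $d\in\Delta$.
Then $\sF_\eta/\sF=\sS$, and the connecting map $\End(S)\to h^1(S,\sF)$ sends the identity to the class of $\eta$.
So this class dies in $\sF_\eta$.
In the exact sequence
\[
0\to h^0(\Omega,\sF)\to h^0(\Omega,\sF_\eta)\to\Hom(\Omega,S)\to h^1(\Omega,\sF)
\]
the last map is injective, because either $\Hom(\Omega,S)=0$, or $S\cong\Omega$ and $\End(\Omega)=k$.
Repeat this transfinitely until all classes in all $h^1(S,\sF)$ have died, skipping those that are already zero.
Repeat the whole procedure countably many times and take the union.
The resulting system $\sF^+$ satisfies (1) and (2), and $h^1(S,\sF^+)=0$ for all new simple objects $S$.

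Let $M_1\subset M$ with $h^1(M/M_1,\sF^+)=0$.
Since $F\oplus V$ is flasque, the map $c(M,\sF^+)\to c(M_1,\sF^+)$ is surjective.
Its kernel receives a map from $c(M/M_1,\sF^+)$ that is bijective in degree $1$, so the kernel has no cohomology in degree $1$.
Hence restriction from $M$ to $M_1$ is surjective on $h^0$ and bijective on $h^1$.
By Lemma~\ref{l-pair}, an object of $\cP$ has a finite filtration whose factors lie in $\cH$ or are new simple objects.
For objects of $\cH$, the complex vanishes in degree $1$.
Now (3) and (4) follow.
\end{proof}

\begin{prop}\label{p-extend}
Let $(E;A,B,C)$ be a marking of $\cH$ for which $\eps$ is admissible.
Then there is a marking $(E';A',B',C')$ of $\cH'$ with the following properties, where $0'=0$ and $(A+B)'=A'+B'$.
\begin{enumerate}
\item There are exact functors $V_F\subset V$ on $\cH$, for $F\in\Phi$, such that $E'i=E\oplus V$, $F'i=F\oplus V_F$, and $V_A\cap V_B=V_C$.
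\item Suppose that $\pi$ has a section $\sigma$ in $\cH$, and put $f=r\circ i\sigma\colon iX\to iW$.
Let $F\in\Psi$, let $e_1,\dots,e_m\in E(W)$ be linearly independent modulo $F(W)$, and let $a_1,\dots,a_m\in\End_\cH(X)$ be not all zero.
Then $\sum_je_jfa_j\notin F'(iX)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: The systems.}
We construct exact functors $V_1,\dots,V_5$ and vector spaces $D_1,\dots,D_5$.
We abbreviate $V_{12}=V_1\oplus V_2$, and so on.
By Lemma~\ref{l-adm}(1), there is a subspace $D_1\subset(A\cap B)(Y)$ that maps isomorphically onto $\Sigma(W)$.
It is finite-dimensional.
Put $V_1=D_1\otimes V_\Omega$, and
\[
\nu(d)=(d,\,d\otimes\pi)\in(A\cap B)(Y)\oplus V_1(Y)\qquad\text{for }d\in D_1.
\]
Now choose successively
\begin{align*}
\sC&=(C\oplus V_{12},\,D_2), &&\text{a hull of }(C\oplus V_1,\,0),\\
\sA&=(A\oplus V_{123},\,D_{123}), &&\text{a hull of }(A\oplus V_{12},\,D_{12}),\\
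\sB&=(B\oplus V_{124},\,D_{124}), &&\text{a hull of }(B\oplus V_{12},\,D_{12}),\\
\sE&=(E\oplus V_{12345},\,D_{12345}), &&\text{a hull of }(E\oplus V_{1234},\,D_{1234}).
\end{align*}
Write $\sE=(E\oplus V,D)$.
For $F=0$, $A$, $B$, $C$, $A+B$, let $\sF=(F\oplus V_F,D_F)$ be the subsystem $0$, $\sA$, $\sB$, $\sC$, $\sA+\sB$ of $\sE$, respectively.
All of these satisfy $h^1(M,\sF)=0$ for $M\in\cP$; for $\sA+\sB$ this holds because it is a quotient of $\sA\oplus\sB$.
Each $(V_j,D_j)$ is cellular.
Hence there are exact sequences of systems
\begin{equation}\label{e-quot}
0\to(E/F,\,D_F^\circ)\to\sE/\sF\to\sV_F\to0,
\end{equation}
in which $\sV_F$ is cellular with functor $V/V_F$.
Here $D_C^\circ=D_1$, and $D_F^\circ=0$ for $F\in\Psi$.

We claim that $h^0(\Omega,\sE)=0$.
Since $\eps$ is admissible, each of the eight systems $(F_*,D_*)$ displayed above has a functor $F_*$ that is exact on $\eps$.
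Hence $h^0(\Omega,-)$ and $h^1(\Omega,-)$ are the kernel and the cokernel of $D_*\to F_*(W)$.
If this map is injective for a system, it is therefore bijective for its hull.
In particular, $D_2\to(C\oplus V_{12})(W)$ is bijective.
By the choice of $D_1$, so is $D_{12}\to((A\cap B)\oplus V_{12})(W)$.
Consequently
\[
D_{123}\to(A\oplus V_{123})(W)\qquad\text{and}\qquad D_{124}\to(B\oplus V_{124})(W)
\]
are bijective.
The intersection of the two targets is the image of $D_{12}$, so $D_{1234}$ maps injectively to $(E\oplus V_{1234})(W)$.
This proves the claim, and shows that
\begin{equation}\label{e-bij}
D\to(E\oplus V)(W)\quad\text{is bijective.}
\end{equation}

\emph{Step 2: The functors.}
Since $c(-,\sE)$ is exact on $\cK$, taking total complexes extends it to a triangulated functor on $D^b(\cK)$.
For $M\in\cP$ we have $h^1(M,\sE)=0$.
For $N=(\Delta,Z)\in\cN$, the map $\Delta\otimes Y\to Z$ is an epimorphism, so $h^0(N,(E,0))=0$.
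Thus $h^0(N,\sE)=0$ by \eqref{e-cell} and \eqref{e-quot}.
It follows that, for $U\in\cK^\sharp$, the cohomology of $c(U,\sE)$ is concentrated in degree $0$.
Call it $E'(U)$.
Then $E'$ is an exact functor on $\cK^\sharp$.
It vanishes on $\Omega$, so it induces an exact functor on $\cH'$.

Let $F\in\{A,B,C\}$.
Embed $U\in\cK^\sharp$ in some $M\in\cP$, and let $F'(U)$ be the image of $h^0(M,\sF)\subset E'(M)$ in $E'(U)$.
Let $U\to M_1$ be any morphism with $M_1\in\cP$, and let $M_2$ be the pushout of $M$ and $M_1$ under $U$.
Then $M_1\to M_2$ is a monomorphism, and $M_2$ and $M_2/M_1$ lie in $\cP$.
By Lemma~\ref{l-hull}(4), every element of $h^0(M_1,\sF)$ lifts to $h^0(M_2,\sF)$, so its image in $E'(U)$ lies in $F'(U)$.
This shows that $F'(U)$ does not depend on $M$, and that $F'$ is a subfunctor of $E'$ on $\cK^\sharp$.
It is flasque by construction.

If $U/U_1\in\cS$, then the bijection $E'(U)\to E'(U_1)$ maps $F'(U)$ onto $F'(U_1)$.
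Hence $F'$, restricted to the reduced objects, is a subfunctor of $E'$ on $\cH'$.
It is flasque there, since monomorphisms between reduced objects are represented by monomorphisms.
Objects of $\cH$ are reduced, and $h^0(Z,\sF)=(F\oplus V_F)(Z)$ for $Z\in\cH$.
This gives (1).

\emph{Step 3: The finiteness conditions.}
In this step we work in $\cV$.
Let $F\in\Phi$.
Replacing $F$ by the exact functor $\widetilde F$ of Lemma~\ref{l-tilde} in the definition of $c(M,\sF)$, we obtain a subcomplex $\tilde c(M,\sF)\subset c(M,\sE)$ that is exact in $M$.
It equals $c(M,\sF)$ if the $\cH$-component of $M$ is a lattice.
Let $q(M,\sF)$ be the quotient complex.

For $M\in\cP$, neither $\tilde c(M,\sF)$ nor $q(M,\sF)$ has cohomology in degree $1$.
For $q$ this follows from $h^1(M,\sE)=0$.
For $\tilde c$ it suffices to consider objects of $\cH$ and new simple objects, where it is known.

For $N=(\Delta,Z)\in\cN$, neither complex has cohomology in degree $0$.
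For $\tilde c$ this follows from $h^0(N,\sE)=0$.
By \eqref{e-quot}, and because $D_1$ is finite-dimensional, $q(N,\sF)$ has the subcomplex
\[
(E/\widetilde F)(Z)\to(E/\widetilde F)(\Delta\otimes Y),
\]
with quotient $c(N,\sV_F)$.
The displayed map is a monomorphism because $E/\widetilde F$ is exact, and \eqref{e-cell} applies to the quotient.

As in Step 2, it follows that $\tilde c(U,\sF)$ and $q(U,\sF)$ have cohomology only in degree $0$ when $U\in\cK^\sharp$.
Thus $F^\sharp(U)=H^0\tilde c(U,\sF)$ defines an exact subfunctor of $E'$ with values in $\cV$.
It vanishes on $\Omega$, so it is an exact functor on $\cH'$.
By \eqref{e-tilde}, the sequence \eqref{e-mv} remains exact on all of $\cH$ when each $F$ is replaced by $\widetilde F$.
Therefore
\[
0\to C^\sharp\to A^\sharp\oplus B^\sharp\to(A+B)^\sharp\to0
\]
is exact, and $A^\sharp\cap B^\sharp=C^\sharp$.

Let $U$ be a lattice.
Embed it in $M\in\cP$.
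After dividing by the torsion subobject, we may assume that $M$ is a lattice, and then so is its $\cH$-component.
Since $F^\sharp(M)\to F^\sharp(U)$ is an epimorphism, $F'(U)=F^\sharp(U)$ in $\cV$ for $F=A$, $B$, $C$.
Hence $A'$, $B'$, $C'$ are almost exact, and $(A'\cap B')(U)/C'(U)$ is finite-dimensional.
So we have constructed a marking.

\emph{Step 4: Proof of \textup{(2)}.}
We have $E'(\Lambda)=h^0(\Lambda,\sE)\cong D$, and restriction to $Y\subset\Lambda$ corresponds to $\nu$.
Let $d_j\in D$ correspond to $e_j$ under \eqref{e-bij}.
Then $e_jr=\nu(d_j)$ and $e_jf=\nu(d_j)\sigma$.
The map \eqref{e-bij} sends $D_F$ into $(F\oplus V_F)(W)$, so the images $\bar d_j\in D/D_F$ are linearly independent.
Since $e_j\in E(W)$, the image of $\nu(d_j)$ in $(V/V_F)(Y)$ vanishes on $W$.
It therefore equals $v_j\pi$, where $v_j$ is the image of $e_jf$ in $(V/V_F)(X)$.
The pairs $(\bar d_j,v_j)$ thus form an element $\xi\in h^0(\Omega^m,\sV_F)$.

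Suppose that $\sum_je_jfa_j\in F'(iX)$.
Then $\sum_jv_ja_j=0$.
Let $X_0\ne0$ be the image of $(a_j)\colon X\to X^m$, and put $M=\Omega^m/X_0$.
Since $V/V_F$ is exact, $\xi$ comes from an element of $h^0(M,\sV_F)$.
But $\delta(M)=-\rk X_0<0$, so $M$ has a nonzero subobject $N=(\Delta,\Delta Y)$ in $\cN$.
The restriction of our element to $N$ is nonzero, because $\Delta\neq0$ and the $\bar d_j$ are independent.
This contradicts \eqref{e-cell}.
\end{proof}

\begin{defi}
An \emph{extension} of marked curve categories is an exact functor $i\colon\cH\to\cH'$ that preserves ranks, lattices, and simple torsion objects, together with a natural inclusion $E\subset E'i$ such that, for all $F\in\Phi$, we have $F=E\cap F'i$ and the induced maps
\[
\Sigma(Z)\to\Sigma'(iZ)\qquad\text{and}\qquad\partial_F(\eta)\to\partial_{F'}(i\eta)
\]
are bijective for all lattices $Z$ and all short exact sequences of lattices $\eta$.
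\end{defi}

\begin{thm}\label{t-step}
Let $\cH$ be a marked curve category in which all lattices of rank $1$ are singular, and let $\eps$ be an admissible sequence of nonzero lattices.
Then there is an extension $i\colon\cH\to\cH'$ such that the marking of $\cH'$ is faithful, all lattices of rank $1$ in $\cH'$ are singular, and $i\eps$ splits.
Moreover, statement \textup{(2)} of Proposition~\ref{p-extend} holds.
\end{thm}

\begin{proof}
Let $\cH'$ be as in Section~\ref{ss-split}.
Take the direct sum of the marking from Proposition~\ref{p-extend} and the marking that Lemma~\ref{l-create} attaches to the sets $\fU^\pm$ of Proposition~\ref{p-rankone}.
By Propositions~\ref{p-curve} and \ref{p-extend}(1), $i$ is an extension for the first summand.
For the second summand, all lattices $iZ$ are regular, and hence all sequences $i\eta$ are admissible.
So $i$ is also an extension for the direct sum, and statement (2) persists.
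A lattice of rank $1$ is singular for the first summand if it comes from $\cH$.
Otherwise it is isomorphic to a member of $\fU^-\cup\fU^+$, and it is singular for the second summand.
\end{proof}

\subsection{The ring}

\begin{prop}\label{p-limit}
Let $n\ge2$.
There exist a countable abelian category $\cH$ with a rank function, a lattice $P$ of rank $n$, and a faithful exact functor $E$ with flasque subfunctors $A$, $B$, and $C\subset A\cap B$, such that the following hold.
\begin{enumerate}[label=\textup{(L\arabic*)}]
\item $\cH$ is Noetherian, its torsion objects have finite length, and all defects $\partial_F(\eps)$ are finite-dimensional.
\item $P$ is regular, and all lattices of rank $1$ are singular.
\item Every admissible sequence of lattices splits.
\item Let $W$ be a lattice and $F\in\Psi$.
Let $e_1,\dots,e_m\in E(W)$ be linearly independent modulo $F(W)$, and let $a_1,\dots,a_m\in\End(P)$ be not all zero.
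Then there is an $f\colon P\to W$ with $\sum_je_jfa_j\notin F(P)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cH_0$ and $P$ be as in Proposition~\ref{p-start}.
We construct extensions $\cH_0\to\cH_1\to\cdots$ with faithful markings.
At stage $t$ we consider a short exact sequence of nonzero lattices from some $\cH_s$ with $s\le t$.
If its image in $\cH_t$ is admissible, we obtain $\cH_{t+1}$ from Theorem~\ref{t-step}.
Otherwise we put $\cH_{t+1}=\cH_t$.
Since each $\cH_s$ is countable, we can arrange that, up to isomorphism, each such sequence in each $\cH_s$ is considered at some stage $t\ge s$.

Let $\cH$ be the direct limit of these categories, and let $E$, $A$, $B$, $C$ be the direct limits of the corresponding functors.
The transition functors are exact, and they are faithful because the markings are.
So $\cH$ is abelian, and every object, subobject, and short exact sequence of $\cH$ comes from some $\cH_s$.
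In particular, lattices remain lattices and simple torsion objects remain simple in $\cH$.
Thus $\cH$ is Noetherian by \eqref{e-noeth}.
The spaces $\Sigma(Z)$ and $\partial_F(\eps)$ do not change under extensions, so they do not change in the limit.
This gives (L1), (L2), and (L3).

For (L4), choose $s$ such that $W$, the $e_j$, and the $a_j$ are defined in $\cH_s$.
The split sequence $0\to W\to P\oplus W\to P\to0$ is considered at some stage $t\ge s$, and Theorem~\ref{t-step} provides a suitable $f$ in $\cH_{t+1}$.
An element that lies outside $F(P)$ at one stage does so at all later stages.
\end{proof}

From now on, $\cH$ and $P$ are as in Proposition~\ref{p-limit}, and $R=\End(P)$.
For $Z\in\cH$, the group $\Hom(P,Z)$ is a right $R$-module and $\Hom(Z,P)$ is a left $R$-module.
Lemma~\ref{l-adm} holds in $\cH$, with the same proof.

\begin{lemma}\label{l-length}
Let $\eps\colon0\to W\xrightarrow{\iota}Y\xrightarrow{\pi}X\to0$ be an exact sequence of lattices.
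\begin{enumerate}
\item The right $R$-module $\Hom(P,X)/\pi\Hom(P,Y)$ has finite length.
\item The left $R$-module $\Hom(W,P)/\Hom(Y,P)\iota$ has finite length.
\end{enumerate}
\end{lemma}

\begin{proof}
For a short exact sequence of lattices $\eta$, put $d(\eta)=\sum_{F\in\Phi}\dim\partial_F(\eta)$.

(1) For $f\colon P^m\to X$, let $\eps_f$ be the short exact sequence defined by the epimorphism $\pi_f=(\pi,f)\colon Y\oplus P^m\to X$.
Then
\[
\partial_F(\eps_f)=\{\,e\in E(X)\mid e\pi\in F(Y),\ ef\in F(P^m)\,\}/F(X).
\]
This is a subspace of $\partial_F(\eps)$, and it can only shrink when components are added to $f$.
Let $M\subset\Hom(P,X)$ be a submodule containing $\pi\Hom(P,Y)$.
Let $d(M)$ be the minimum of $d(\eps_f)$ over all $f$ with components in $M$.
We claim that, if $f$ attains this minimum, then every $g\in M$ factors through $\pi_f$.
Granting the claim, $M\subsetneq M'$ implies $d(M)>d(M')$.
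Since $0\le d(M)\le d(\eps)$, this proves (1).

Let $Y'$ be the kernel of $(\pi_f,-g)\colon(Y\oplus P^m)\oplus P\to X$, and let $p\colon Y'\to P$ be the projection, which is an epimorphism.
We must show that $p$ splits.
Let $F\in\Phi$ and $e\in E(P)$ with $ep\in F(Y')$.
Since $F$ is flasque, there is a pair $(u,v)\in F(Y\oplus P^m)\oplus F(P)$ with the same restriction to $Y'$ as $(0,e)$.
Since $E$ is exact, $(-u,e-v)=(e'\pi_f,-e'g)$ for some $e'\in E(X)$.
Thus $e'$ represents an element of $\partial_F(\eps_f)$, which equals $\partial_F(\eps_{(f,g)})$ by minimality.
Hence $e'g\in F(P)$, and $e\in F(P)$.
So the sequence defined by $p$ is admissible, and it splits by (L3).

(2) For $b\colon W\to P^m$, let $\eps^b\colon0\to P^m\to Y_b\to X\to0$ be the pushout of $\eps$.
Then $\partial_F(\eps^b)=(E(X)\cap F(Y_b))/F(X)$ is a subspace of $\partial_F(\eps)$, and it can only grow when components are added to $b$.
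Let $M\subset\Hom(W,P)$ be a submodule containing $\Hom(Y,P)\iota$.
Choose $b$ with components $b_j\in M$ such that $d(\eps^b)$ is maximal.
As in (1), it suffices to show that every $c\in M$ lies in $\Hom(Y,P)\iota+\sum_jRb_j$.

Consider the exact sequence $0\to P\to Y_{(b,c)}\to Y_b\to0$.
Let $F\in\Phi$ and $e\in E(Y_b)\cap F(Y_{(b,c)})$.
The inclusion $P^m\to Y_b$ lifts to $Y_{(b,c)}$, so $e$ restricts to an element of $F(P^m)$.
Choose $e_0\in F(Y_b)$ with the same restriction.
By maximality,
\[
e-e_0\in E(X)\cap F(Y_{(b,c)})=E(X)\cap F(Y_b).
\]
Hence $e\in F(Y_b)$.
The sequence is therefore admissible, and it has a retraction $\rho\colon Y_{(b,c)}\to P$.
Composing $\rho$ with the two equal maps $W\to Y\to Y_{(b,c)}$ and $W\to P^m\oplus P\to Y_{(b,c)}$ gives $(\rho|_Y)\iota=(\rho|_{P^m})b+c$, as required.
\end{proof}

\begin{lemma}\label{l-generate}
Let $X$ be a lattice and $0\ne a\in R$.
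Let $\pi\colon P^m\to X$ be such that $fa$ factors through $\pi$ for every $f\colon P\to X$.
Then $\pi$ is an epimorphism with regular kernel.
If $X$ is regular, then $\pi$ splits.
\end{lemma}

\begin{proof}
Let $F\in\Psi$ and $e\in E(X)$ with $e\pi\in F(P^m)$.
Then $efa\in F(P)$ for all $f$, so $e\in F(X)$ by (L4).
For $F=0$ this says that $E(\pi)$ is injective.
Since $E$ is faithful and exact, $\pi$ is an epimorphism.
For $F=A$, $B$, $A+B$ it says that the sequence defined by $\pi$ has $\partial_F=0$.
As $P^m$ is regular, the remaining claims follow from Lemma~\ref{l-adm} and (L3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-main}]
We show that the countable ring $R=\End(P)$ has the stated properties.

\emph{Right ideals.}
For a right ideal $I$, let $X_I=\sum_{a\in I}aP\subset P$.
Since $\cH$ is Noetherian, $X_I$ is the image of some $(a_1,\dots,a_m)\colon P^m\to P$ with $a_j\in I$.
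Then
\[
\textstyle\sum_ja_jR\subset I\subset\Hom(P,X_I),
\]
and the quotient of the two outer terms has finite length by Lemma~\ref{l-length}(1).
Hence $I$ is finitely generated.
Moreover, $I'/I$ has finite length whenever $I\subset I'$ and $X_I=X_{I'}$.
If only $\rk X_I=\rk X_{I'}$, then $X_{I'}/X_I$ has finite length.
In a descending chain between $I'$ and $I$, all but finitely many factors then have finite length, so $I'/I$ has Krull dimension at most $1$.
Since $\rk X_I$ takes finitely many values, $R_R$ has Krull dimension at most $2$.

\emph{Left ideals.}
For $a\colon P\to P^m$, let $W_a\subset P^m$ be the preimage of the torsion subobject of $P^m/aP$.
Given a left ideal $J$, choose $a$ with components $a_j\in J$ such that $\rk aP$ is maximal and, subject to this, the length of $W_a/aP$ is minimal.
Denote these two numbers by $\rho(J)$ and $\ell(J)$.
Let $c\in J$.
The projection $(a,c)P\to aP$ is an epimorphism of lattices of the same rank, so it is an isomorphism.
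Hence $W_{(a,c)}\to W_a$ is a monomorphism, and it is an isomorphism by the minimality of $\ell(J)$.
Thus $c$ factors through $a\colon P\to W_a$, and
\[
\textstyle\sum_jRa_j=\Hom(P^m,P)a\subset J\subset\Hom(W_a,P)a .
\]
By Lemma~\ref{l-length}(2), $J/\sum_jRa_j$ has finite length, so $J$ is finitely generated.
If $J\subset J'$ and $\rho(J)=\rho(J')$, then $\ell(J')\le\ell(J)$.
In case of equality the same $a$ serves for both, so $J'/J$ has finite length.
As on the right, it follows that ${}_RR$ has Krull dimension at most $2$.

\emph{Simplicity and center.}
Let $I$ be an ideal and $0\ne a\in I$.
Choose $\pi\colon P^m\to P$ whose components generate $I$ as a right ideal.
For $f\in R$, the element $fa$ lies in $I$, so it factors through $\pi$.
By Lemma~\ref{l-generate}, $\pi$ splits, and hence $I=R$.

Let $z\in R$ be central and $e\in E(P)$.
Then $efz-(ez)f=0$ for all $f\in R$.
By (L4) with $F=0$, the vectors $e$ and $ez$ are linearly dependent.
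So $z$ acts on $E(P)$ as a scalar.
Since $E$ is faithful, $z\in k$.

\emph{Global dimension at most $3$.}
A finitely generated right $R$-module is the cokernel of a map $R^s\to R^t$, which is induced by a morphism $P^s\to P^t$.
If $X$ is the kernel of this morphism, then $\Hom(P,X)$ is a second syzygy, and it is finitely generated.
Choose $\pi\colon P^m\to X$ whose components generate it, and let $X'=\ker\pi$.
Then $\Hom(P,X')$ is a third syzygy, and $X'$ is regular by Lemma~\ref{l-generate} with $a=1$.
Choose $\pi'\colon P^{m'}\to X'$ in the same way.
By the same lemma, $\pi'$ splits, so $\Hom(P,X')$ is projective.
Thus the right global dimension of $R$ is at most $3$.
It equals the left global dimension, because $R$ is Noetherian.

\emph{Uniform dimension.}
We claim that $\udim\Hom(P,W)=\rk W$ for every lattice $W$.
If $u$ is a nonzero morphism whose source is a lattice $Z$, then $uh\ne0$ for some $h\colon P\to Z$.
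This follows by applying (L4) to a nonzero element of the form $eu$.
In particular, $\Hom(P,W)\ne0$ if $W\ne0$.
Suppose that $\rk W=1$, and let $f$, $g\colon P\to W$ be nonzero.
Then $fP\cap gP\ne0$, so the map $P\times_WP\to W$ is nonzero.
Hence $fR\cap gR\ne0$, and $\Hom(P,W)$ is uniform.
By (C2) at a finite stage, an arbitrary lattice $W$ contains a direct sum of $\rk W$ lattices of rank $1$, and it has a filtration whose factors are $\rk W$ such lattices.
The claim follows, since $\Hom(P,-)$ is left exact.
In particular, $R$ has uniform dimension $n$.

\emph{Projective modules.}
A finitely generated projective right $R$-module has the form $\Hom(P,W)$, where $W$ is a direct summand of some $P^m$.
Then $W$ is regular, so $\rk W\ne1$ by (L2).
Hence the module is not uniform.

A domain that is Morita equivalent to $R$ would be Noetherian, hence uniform as a right module over itself.
It would correspond to a uniform finitely generated projective $R$-module, so there is no such domain.
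By the theorem of Faith and Michler, the global dimension of $R$ is therefore exactly $3$.
Finally, $R$ has zero divisors because it is not a domain.
If $n=2$, an idempotent other than $0$ and $1$ would generate a uniform projective right ideal.
\end{proof}

\begin{remark}
\begin{enumerate}
\item For the rings of Theorem~\ref{t-main} we still have $K_0(R)\cong G(R)\times\mathbb Z$, as for Dedekind prime rings.
But none of the classes of rank $1$ contains a projective module.
\item The finiteness of $k$ enters through the class number in Proposition~\ref{p-start}, through (C1), and through \eqref{e-tight}.
It keeps the defects finite-dimensional, and this is what makes $R$ Noetherian.
The construction does not apply to algebras over infinite fields.
\item Proposition~\ref{p-rankone} uses that $\pm1$ are the nonzero values of $\delta$ closest to $0$.
The method therefore excludes only projective modules of rank $1$.
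We do not know whether the least rank of a nonzero projective module over a simple Noetherian ring of finite global dimension can be arbitrarily large.
\end{enumerate}
\end{remark}

\end{document}
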